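\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Singular DUY theorem and restriction]{A Donaldson-Uhlenbeck-Yau theorem for normal varieties with sharp restriction estimates}
\author{Claude}
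\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the singular Donaldson-Uhlenbeck-Yau theorem by determining how its solution behaves under restriction. Let $h$ be the admissible Hermitian-Einstein metric of a stable reflexive sheaf over an arbitrary normal projective variety. For a random complete intersection of hypersurfaces of degree $k$, of any positive dimension, the Hermitian-Einstein metric of the restricted sheaf differs from $h$ by $k^{-1+o(1)}$, uniformly on compact subsets of the regular locus. The connections differ there by $k^{-1/2+o(1)}$ in mean square. Both exponents are optimal, and they do not depend on the singularities. This answers a question of Chen and Wentworth in a sharp form, and it gives an analytic proof of the Mehta-Ramanathan restriction theorem over normal varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

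A slope stable vector bundle over a compact K\"ahler manifold carries a Hermitian-Einstein (HE) metric. This is the theorem of Narasimhan and Seshadri \cite{NS} for curves, and the Donaldson-Uhlenbeck-Yau (DUY) theorem \cite{Don85,UY,Don87} in general. Bando and Siu \cite{BS} extended it to reflexive sheaves. Chen and Wentworth \cite{CW} allowed the base to be a normal projective variety which is smooth in codimension two, and Chen \cite{Chen} removed the hypothesis on the singularities. Existence theorems are now also available for singular K\"ahler metrics \cite{CGNPPW}, non-K\"ahler varieties \cite{Pan}, nef and big classes \cite{Jin}, and Higgs sheaves over singular spaces \cite{ZZZ}.

By the Mehta-Ramanathan (MR) theorem \cite{MR,Fle}, stability passes to general complete intersections of high degree. Such a subvariety therefore has its own HE metric, but the existence theorems do not compare it with the ambient one. The HE equation is not preserved by restriction, and the error in the equation does not become small as the degree grows. Chen and Wentworth related the two metrics by degenerating a manifold to the cone over a hypersurface, where the Hermitian-Yang-Mills (HYM) connection is determined by that of the hypersurface. They asked whether the original connection is recovered as the degree tends to infinity, with an analytic proof of the MR theorem in view \cite[\S1.1]{CW}.

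In this paper we add this conclusion to the singular DUY theorem. We do so for all normal projective varieties, all stable reflexive sheaves and complete intersections of every dimension, and we find the exact exponents of convergence.

\subsection{Main results}

Let $Y\subset\PP^N$ be a normal projective variety of dimension $n\geq2$, and let $\omega\in c_1(\OO(1))$ be the Fubini-Study form. Let $\F$ be a stable reflexive sheaf over $Y$. Write $Z$ for the union of the singular sets of $Y$ and $\F$, and put $Y^\circ=Y\setminus Z$.

Fix $1\leq m<n$ and put $p=n-m$. Choose $p$ hypersurfaces of degree $k$ independently, using the Fubini-Study probability measure of the $U(N+1)$-invariant inner product on $H^0(\PP^N,\OO(k))$. Let $V$ be their intersection with $Y$. Almost surely $V$ is a normal variety of dimension $m$, it is cut out transversely along $Y^\circ$, and $V\cap Z$ has codimension at least two in $V$. Put $\F_V=(\F|_V)^{**}$. Integral norms on $V$ are taken with respect to
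$$\mu=k^{-p}\omega^m|_V\ ,$$
which has total mass $\deg Y$.

\subsubsection{Singular DUY theorem with restriction}

\begin{thm}[{\sc Singular DUY with restriction}]\label{main}
Let $h$ be the admissible HE metric on $\F$, with Chern connection $A$. Fix a compact set $Q\subset Y^\circ$ and $\epsilon>0$. The following hold with probability tending to one as $k\to\infty$.
\begin{itemize}
\item[(I)] $\F_V$ is stable.
\item[(II)] Its admissible HE metric $h_V=he^s$ can be scaled so that
$$\|\tanh s\|_{W^{1,2}(V)}\leq k^{-1/2+\epsilon}\ .$$
\item[(III)] With this scaling, $h_V$ and its Chern connection $A_V$ satisfy
$$\sup_{V\cap Q}|s|\leq k^{-1+\epsilon}\ ,\qquad \|A_V-A|_V\|_{L^2(V\cap Q)}\leq k^{-1/2+\epsilon}\ .$$
\end{itemize}
\end{thm}

The estimate in (II) includes the part of $V$ near the singular set. For $m=n-1$, part (III) answers the question above. For $m=1$ it exhibits the singular DUY metric as a limit of Narasimhan-Seshadri metrics on smooth curves. The proof uses no restriction theorem, so (I), together with the openness of stability, is an analytic proof of the MR theorem over normal varieties.

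\subsubsection{Optimality}

Let $F$ be the curvature of $A$. If $\ii F$ is a constant multiple of $\omega\Id$, then $h|_V$ is already HE. In every other case both exponents in (III) are exact.

\begin{thm}[{\sc Optimality}]\label{optimal}
Let $\lambda$ be the constant in \eqref{HE}. Suppose that $\ii F\neq\lambda\omega\Id$ at an interior point of $Q$. Then there is $c>0$ such that, with probability tending to one and for every scaling of $h_V$,
$$\sup_{V\cap Q}|s|\geq ck^{-1}\ ,\qquad \|A_V-A|_V\|_{L^2(V\cap Q)}\geq ck^{-1/2}\ .$$
\end{thm}

\begin{rmk}
The existence of $h$ and $h_V$ is taken from \cite{CW,Chen}. We do not determine the lower order factors hidden in $k^\epsilon$. Randomness cannot be replaced by smoothness and equidistribution of $V$; see Example \ref{example}.
\end{rmk}

\subsection{Sketch of the proofs}

The subvariety $V$ fills $Y$ at the scale $k^{-1/2}$. The error $K$ in the HE equation for $h|_V$ depends on the tangent plane of $V$, and its average over all planes is zero. So the problem is one of homogenization.

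The first step is a local Poincar\'e inequality on $V$. The bounds of Ancona and Gayet \cite{AG1,AG2} for the first eigenvalue lose at least a fixed power of $k$, which is too much here. We use the Bochner-Martinelli kernel of a complete intersection, due to Stout \cite{Stout} and Hatziafratis \cite{Hat}. Its leading term at distances much larger than $k^{-1/2}$ gives a positive mean value formula. Combined with equidistribution in the sense of Shiffman and Zelditch \cite{SZ}, this shows that $K$ is small in a negative Sobolev norm on balls of bounded geometry.

The main difficulty is near the singular set, where $Y$ can have necks thinner than $k^{-1/2}$ and $F$ is only in $L^2$. We show that these necks lie close to a fixed divisor, and we prove a Hardy inequality on $V$ for the distance to that divisor. This makes the estimate for $K$ global. We then test the equation with the bounded endomorphism $\tanh s$, using the identities of Uhlenbeck-Yau and Simpson \cite{UY,Sim}. Bounded test functions are familiar from equations with $L^1$ data \cite{BG}. This gives the rate $k^{-1/2}$.

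A duality argument of Aubin-Nitsche type doubles the exponent in a weak norm. An interior estimate, in the spirit of Avellaneda and Lin \cite{AL}, turns this into the uniform bound.

\section{Admissible connections and random complete intersections}

\subsection{Admissible HE metrics}

We use the singular DUY theorem in the following form. It is \cite[Thm.\ 1.1]{CW} if $Y$ is smooth in codimension two. In general it is \cite[Thm.\ 1.1]{Chen} together with the regularity results of that paper.

\begin{thm}\label{DUY}
A stable reflexive sheaf $\F$ over a normal projective variety $Y\subset\PP^N$ has a smooth metric over $Y^\circ$, unique up to scaling, such that $F\in L^2$ and
\begin{equation}\label{HE}
\ii F\wedge\omega^{n-1}=\lambda\,\omega^n\Id\ ,\qquad \lambda=\frac{2\pi\deg\F}{\rk\F\,\deg Y}\ .
\end{equation}
Local holomorphic sections of $\F$ have locally bounded norm on $Y$.
\end{thm}

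By uniqueness, the last assertion also holds for $\F^*$ with the dual metric. The constant $\lambda$ is the same for $\F$ and $\F_V$. A parallel endomorphism of $\F|_{Y^\circ}$ extends holomorphically across $Z$, so it is scalar by stability.

Put $\nu=\omega^n|_Y$, $V^\circ=V\cap Y^\circ$ and $dd^c=\frac{\ii}{2\pi}\partial\db$. For an $(m,m)$-form $\beta$ on $Y^\circ$, possibly with values in $\End\F$, set
$$\beta_V=\frac{\beta|_V}{\omega^m}\ ,\qquad \beta_Y=\frac{\beta\wedge\omega^p}{\omega^n}\ .$$
Endomorphisms are differentiated with $A$ and measured with $h$. Define
$$\Delta_Vg=(\ii\partial\db g\wedge\omega^{m-1})_V\ ,\qquad \Delta_Yg=(\ii\partial\db g\wedge\omega^{m-1})_Y\ .$$
By \eqref{HE}, $\Delta_Y$ is a negative multiple of $\nabla^*\nabla$ on $\End\F$. The forms that matter below are
\begin{equation}\label{forms}
\kappa=(\ii F-\lambda\omega\Id)\wedge\omega^{m-1}\ ,\qquad \beta(g)=\ii\partial\db g\wedge\omega^{m-1}-(\Delta_Yg)\,\omega^m\ .
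\end{equation}
They satisfy $\kappa_Y=0$ and $\beta(g)_Y=0$. We put $K=\kappa_V$.

Let $d$ be the Fubini-Study distance on $\PP^N$, scaled to be Euclidean at the origin of unitary affine coordinates. Let $\NN_t(\cdot)$ denote the $t$-neighborhood in $\PP^N$. The balls $B(y,r)$ are intrinsic balls of $Y^\circ$. For functions or endomorphisms on $V$, the symbol $\nabla$ denotes the derivative along $V$, and
$$\|u\|=\|u\|_{L^2(\mu)}\ ,\quad \|u\|_W=\|u\|+\|\nabla u\|\ ,\quad [u]_{\theta,B}=\Bigl(\frac1{\mu(B)}\int_B|u|^\theta d\mu\Bigr)^{1/\theta}.$$
We abbreviate $[u]_B=[u]_{2,B}$. Let $\WW$ be the class of bounded, locally Lipschitz $u$ on $V^\circ$ with $\|\nabla u\|<\infty$.

If $X=Y$ or $X=V$, then $X\cap\NN_t(X\cap Z)$ has volume $O(t^4)$. There are cut-off functions $\zeta_t$, vanishing on $\NN_t(X\cap Z)$ and equal to one outside $\NN_{2t}(X\cap Z)$, with
\begin{equation}\label{cutoff}
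|\nabla\zeta_t|^2+|dd^c\zeta_t|\leq Ct^{-2}\ .
\end{equation}
In particular $\zeta_tu\to u$ in $\|\cdot\|_W$ for $u\in\WW$.

\subsection{The regularity scale}

Let $\II$ be the second fundamental form of $Y^\circ$. For a small constant $c_0>0$ define
$$\ell(y)=c_0\sup\bigl\{r\leq1:\ B(y,r)\Subset Y^\circ,\ |\II|\leq r^{-1}\text{ and }|F|\leq r^{-2}\text{ on }B(y,r)\bigr\}\ .$$
This function is $c_0$-Lipschitz. We take $c_0$ so small that $B(y,100\ell(y))$ is a graph of slope at most $1/100$ over $T_yY$. All derivatives of this graph have scale invariant bounds. Since $d_AF=d_A^*F=0$, interior estimates give, with $\ell=\ell(y)$,
\begin{equation}\label{Fbounds}
\sup_{B(y,10\ell)}\ell^{2j}|\nabla^jF|^2\leq C_j\,\ell^{-2n}\int_{B(y,20\ell)}|F|^2d\nu\ .
\end{equation}

\begin{lem}\label{scale}
There is a proper algebraic subset $D\subset Y$ containing $Z$ such that, for $0<t\leq1$,
$$\{\ell<t\}\subset\NN_{Ct}(D)\cup\Sigma_t\ ,\qquad \nu(\Sigma_t)\leq Ct^4\ .$$
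If the condition on $F$ is omitted from the definition of $\ell$, one can take $\Sigma_t=\emptyset$.
\end{lem}

\begin{proof}
Let $r(y)$ be the supremum above without the condition on $F$. It is $1$-Lipschitz. We first find $D$ with $d(y,D)\leq Cr(y)$. We may assume that $r(y)$ is small and $d(y,Z)>100r(y)$.

Let $y'$ minimize $r+\frac1{10}\operatorname{dist}_{Y^\circ}(y,\cdot)$ on the closure of $B(y,20r(y))$, and put $r'=r(y')$. Then $y'\in B(y,10r(y))$, $r'\leq r(y)$, and $r\geq r'/2$ on $B(y',3r')$. Thus $|\II|\leq2/r'$ on $B(y',3r')$, while $|\II|\geq1/r'$ at some point $y''$ in the closure of $B(y',r')$.

The derivative of the Gauss map $\gamma$ of $Y$ is $\II$. We regard $\gamma$ as a map to projective space by the Pl\"ucker embedding. After rescaling by $r'$, the restriction of $\gamma$ to a small graph around $y''$ belongs to a compact family of nonconstant holomorphic maps on a ball in $\C^n$. Each member of this family crosses transversely some hyperplane which does not contain $\gamma(Y^\circ)$, and so do all nearby members. Hence finitely many such hyperplanes $H_i$ serve for the whole family. Take for $D$ a nonempty proper algebraic subset containing $Z$ and all $\gamma^{-1}(H_i)$. Then $d(y,D)\leq Cr(y)$.

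Now let $1\ll C'\ll C$. If $d(y,D)\geq Ct$, the ball $B(y,C't)$ has bounded geometry after rescaling. By the $\epsilon$-regularity theorem for Yang-Mills connections \cite{Nak}, either $\ell(y)\geq t$ or $\int_{B(y,C't)}|F|^2d\nu\geq ct^{2n-4}$. By Vitali's covering lemma, the points of the second kind form a set of volume $O(t^4)$.
\end{proof}

\subsection{Random complete intersections}

Write $V=Y\cap\{\sigma_1=\dots=\sigma_p=0\}$, where the $\sigma_j$ are independent invariant Gaussian sections of $\OO(k)$ with $\EE|\sigma_j(x)|^2=1$. Put
$$\tau=k^{-1/2}\ ,\qquad J=\tau^p\,\bigl|(\nabla\sigma_1\wedge\dots\wedge\nabla\sigma_p)|_{TY}\bigr|\ .$$
We write $X\prec X'$ if, for every $\epsilon>0$, with probability tending to one, $X\leq k^\epsilon X'$ holds simultaneously for all functions, forms, points and radii in the statement.

\begin{lem}\label{equi}
The following hold outside an event of probability $O(k^{-\infty})$.
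\begin{enumerate}
\item $\sup|\sigma_j|\leq\log k$.
\item $\mu(\NN_r(x))\leq(\log k)^Cr^{2n}$ for $x\in Y$ and $r\geq\tau$.
\item For every smooth scalar $(m,m)$-form $\beta$ supported in $\{\ell\geq\tau\}$,
$$\Bigl|\int\beta_V\,d\mu-\int\beta_Y\,d\nu\Bigr|\leq(\log k)^C\tau^2\int\sup_{B(y,\tau)}|dd^c\beta|\ d\nu(y)\ .$$
\end{enumerate}
\end{lem}

\begin{proof}
By Bernstein's inequality, $|\sigma_j|$ has Lipschitz constant at most $Ck\sup|\sigma_j|$. So (1) follows from the Gaussian tail bound on a net of mesh $c/k$.

Let $V_j=Y\cap\{\sigma_1=\dots=\sigma_j=0\}$ and $\mu_j=k^{-j}\omega^{n-j}|_{V_j}$. The Poincar\'e-Lelong formula reads
\begin{equation}\label{PL}
k^{-j}[V_j]-k^{1-j}\omega\wedge[V_{j-1}]=\tau^2\,dd^c\bigl(\log|\sigma_j|^2\,k^{1-j}[V_{j-1}]\bigr)\ .
\end{equation}
Condition on $V_{j-1}$, and let $X$ be the $\mu_{j-1}$-average of $|\log|\sigma_j||$ over a fixed ball. Jensen's inequality gives $\EE e^X\leq C$. Hence we may assume $X\leq\log^2k$ for all balls of radius $2\tau$ centered on a $\tau$-net of $\PP^N$. Testing \eqref{PL} with a cut-off function times $\omega^{n-j}$ now gives
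$$\mu_j(\NN_r(x))\leq C\log^2k\ \mu_{j-1}(\NN_{6r}(x))\qquad(r\geq\tau)\ .$$
Since $\nu(\NN_r(x))\leq Cr^{2n}$, this proves (2) for every $\mu_j$. It follows that
$$\int_{\NN_\tau(x)}|\log|\sigma_j||\,d\mu_{j-1}\leq(\log k)^C\tau^{2n}\ .$$
For (3), test \eqref{PL} with $\beta\wedge\omega^{p-j}$, sum over $j$, and cover the support of $\beta$ by intrinsic balls of radius $\tau/2$ with bounded overlap.
\end{proof}

For a measurable function $f$ on the bundle of complex $m$-planes in $TY^\circ$, let $\bar f$ be its fiber average and put $f_V(y)=f(T_yV)$. If $f$ is defined by a form $\beta$, then $f_V=\beta_V$, and $\bar f=\beta_Y$ by unitary invariance.

\begin{lem}\label{KR}
Let $f$ be deterministic. It may depend on $k$.
\begin{enumerate}
\item $\EE\int f_V\,d\mu=\int\bar f\,d\nu$, and
$$\EE\Bigl|\int f_V\,d\mu-\int\bar f\,d\nu\Bigr|\leq(\log k)^C\tau^n\Bigl(\int\overline{|f|^2}\,d\nu\Bigr)^{1/2}.$$
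\item Let $w=J^{-2}$, or let $w=f_V$ with $f\geq0$ and $\bar f\leq1$. Put $R=k^\epsilon$ and $\rho=R\tau$. There is $L=L(\epsilon)$ such that, with probability $1-O(k^{-1})$, every $x\in Y$ has a radius $r\in[50\rho,L\rho/4]$ with
$$\int_{|d(x,\cdot)-r|\leq20\rho}w\,d\mu\leq R\rho^{2n}\ .$$
\end{enumerate}
\end{lem}

\begin{proof}
At $y\in Y^\circ$, the vectors $\sigma(y)$ and $\tau\nabla\sigma(y)|_{T_yY}$ are independent standard Gaussians. By the Kac-Rice formula (see \cite{BSZ}), the expected measure $\EE(w\mu)$ has density $c\,\EE(J^2w)$ with respect to $\nu$. This is a constant if $w=J^{-2}$. If $w=f_V$ it is $\bar f$, by unitary invariance and the case $f=1$.

The covariance kernel of $\sigma_j$ has modulus $\cos^kd(x,y)$. At $M$ points with mutual distances at least $\tau\log k$, the covariance matrix of the vectors above is therefore $\Id+O(k^{-\infty})$. Their joint density is at most $1+O(k^{-\infty})$ times that of independent Gaussians of variance $1+O(k^{-\infty})$. Also $J^2w$ is homogeneous in $\nabla\sigma$. So for $w\geq0$ the $M$-point Kac-Rice density at such points is at most $1+O(k^{-\infty})$ times the product of the one-point densities. Only tangent spaces of $Y$ enter, so this is uniform on $Y^\circ$.

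For (1), we may assume $f\geq0$ and $\int\overline{f^2}d\nu=1$. Let $X=\int f_Vd\mu$, so that $\EE X^2\leq C$. Let $\Omega$ be the event on which Lemma \ref{equi} holds. On $\Omega$, pairs of points at distance less than $\tau\log k$ contribute at most $(\log k)^C\tau^{2n}\int f_V^2d\mu$ to $X^2$. Hence
$$\EE(X^21_\Omega)\leq(\EE X)^2+(\log k)^C\tau^{2n}\ ,\qquad \EE(X1_{\Omega^c})=O(k^{-\infty})\ .$$
Thus $\EE((X-\EE X)^21_\Omega)\leq(\log k)^C\tau^{2n}$, and (1) follows.

For (2), fix $M>(n+1)/\epsilon$. Let $x$ belong to a $\rho$-net of $Y$, which has $O(k^n)$ points. Consider the $M$ shells $|d(x,\cdot)-50j\rho|\leq21\rho$, $1\leq j\leq M$. The product of the integrals of $w$ over them has expectation $O(\rho^{2nM})$. So the probability that all these integrals exceed $R\rho^{2n}$ is $O(R^{-M})$. Sum over the net and take $L=200M$.
\end{proof}

Fix $\delta>0$. We call $B(z,r)$ \emph{regular} if $k^\delta\tau\leq r\leq\ell(z)$. Statements about regular balls hold for every fixed $\delta$. By Lemma \ref{equi} (3), we have $\mu(B)\asymp r^{2n}$ for regular balls and their doubles.

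\section{Poincar\'e and Hardy inequalities}

In affine coordinates $V^\circ$ is a minimal submanifold of $\C^N$. So for Lipschitz $v$ with compact support in $V^\circ\cap\NN_r(x)$, with $r$ small,
\begin{equation}\label{MS}
\Bigl(\int_V|v|^{\frac{2m}{2m-1}}\omega^m\Bigr)^{\frac{2m-1}{2m}}\leq C\int_V|\nabla v|\,\omega^m\ ,\qquad \|v\|\leq Cr\|\nabla v\|\ .
\end{equation}
The first inequality is that of Michael and Simon \cite{MiSi}. The second follows by integrating $\Delta_V|z|^2\geq c$ against $v^2$, in coordinates centered at $x$. The constants do not depend on $V$.

Put $q=4n/(2n-1)$. Apply the first inequality finitely many times to $\zeta|u|^\theta$, with cut-off functions $\zeta$ and exponents $1\leq\theta\leq2$. On a regular ball $B$ of radius $R\tau$ this gives
\begin{equation}\label{MS2}
[u]_{q,B}\leq R^{C_n}\bigl(R\tau[\nabla u]_{2B}+[u]_{1,2B}\bigr)\ ,
\end{equation}
because $V\cap B$ has volume $\asymp R^{2p}$ when $B$ is rescaled to unit size. Here and below $C_n$ depends only on $n$.

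\subsection{A mean value inequality}

\begin{lem}\label{kernel}
Let $R\geq4$, and let $f_1,\dots,f_p$ be holomorphic on $\{|w|<3R\}\subset\C^n$ with $|f_j|\leq\Lambda e^{|w|^2/2}$. Suppose that their common zero set $X$ contains $0$ and that $J_0=e^{-p|w|^2/2}|df_1\wedge\dots\wedge df_p|$ does not vanish on $X$. If $v:X\to[0,1]$ is Lipschitz and $v(0)=0$, then
$$R^{-2n}\int_{X\cap\{|w|\leq R\}}v\ \leq\ C\Lambda^p\int_{X\cap\{|w|\leq2R\}}\bigl(|\nabla v|\,|w|^{1-2m}+R^{-2n-1}\bigr)J_0^{-1}\ .$$
\end{lem}

\begin{proof}
Put $\xi=\sum w_i\partial/\partial w_i$ and
$$\theta=\partial\log|w|^2\ ,\qquad \eta_j=\sum_i\Bigl(\int_0^1(\partial_if_j)(tw)\,dt\Bigr)dw_i\ .$$
Then $\iota_\xi\eta_j=f_j$ and $\iota_\xi\db\theta=0$. Divide the $(n,m-1)$-form
$$\Theta=\eta_1\wedge\dots\wedge\eta_p\wedge\theta\wedge(\db\theta)^{m-1}$$
by $df_1\wedge\dots\wedge df_p$. This gives an $(m,m-1)$-form $\Gamma$ on $X\setminus0$. At points of $X\setminus0$, the $(n,m)$-form $\db\Theta$ is annihilated by $\iota_\xi$, so it vanishes there. Hence $d\Gamma=0$.

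The form $\Theta$ depends only on the restrictions of the $\eta_j$ to $\ker\theta=w^\perp$. Let $e\perp w$ be a unit vector, and put $\varrho=|w|$ and $g(t)=(\partial_ef_j)(tw)$. Cauchy's estimate gives $|g(t)|\leq C\Lambda e^{|t|^2\varrho^2/2}$. Therefore
\begin{equation}\label{crude}
|\Gamma|\leq C\Lambda^p|w|^{1-2m}J_0^{-1}\ .
\end{equation}
Now let $R\leq\varrho\leq2R$ and $G(t)=e^{-\varrho^2(t-1)}g(t)$. Then $|G(t)|\leq C\Lambda e^{\varrho^2/2}e^{\varrho^2|t-1|^2/2}$. Cauchy's estimate on discs of radius $1/\varrho$ gives, for $0\leq x\leq1$,
$$|G(1-x)-G(1)|\leq C\Lambda e^{\varrho^2/2}\,\varrho x\,e^{(\varrho x+1)^2/2}\ .$$
Multiply by $e^{-\varrho^2x}$ and integrate, using $x^2\leq x$. We obtain
$$\eta_j(e)=\varrho^{-2}df_j(e)+O(\Lambda\varrho^{-3}e^{\varrho^2/2})\ .$$
With $\gamma=\partial|w|^2\wedge(\db\partial|w|^2)^{m-1}$, it follows that on this annulus
\begin{equation}\label{leading}
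\Gamma=|w|^{-2n}\gamma+O(\Lambda^pR^{-2n}J_0^{-1})\ .
\end{equation}

Let $\chi$ be a nonincreasing radial cut-off which equals $1$ for $|w|\leq R$ and $0$ for $|w|\geq2R$, with $|d\chi|\leq C/R$. Since $v(0)=0$, Stokes' theorem has no contribution from the origin, and
$$\int_Xv\,d\chi\wedge\Gamma=-\int_X\chi\,dv\wedge\Gamma\ .$$
Let $\psi$ be the radial function with $d\psi=|w|^{-2n}d\chi$ which vanishes for $|w|\geq2R$. Then $0\leq\psi\leq R^{-2n}$, and $\psi\geq(2R)^{-2n}$ for $|w|\leq R$. Also
$$\int_Xv\,d\psi\wedge\gamma=-\int_Xv\psi\,d\gamma-\int_X\psi\,dv\wedge\gamma\ ,$$
and $d\gamma$ is a nonzero constant multiple of the volume form of $X$. Finally, $J_0\leq C\Lambda^p$ at $w\in X$, by Cauchy's estimate for $z\mapsto f_j(w+z)e^{-\langle z,w\rangle}$. So $|\psi\gamma|$ is also bounded by the right side of \eqref{crude}. The two identities, with \eqref{crude} and \eqref{leading}, prove the lemma.
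\end{proof}

\subsection{Regular balls}

\begin{lem}\label{micro}
Let $0<\epsilon<\delta/2$, $R=k^\epsilon$ and $\rho=R\tau$. With probability tending to one, for all $z$ with $\ell(z)\geq\frac12k^\delta\tau$ and all Lipschitz functions $u$,
$$\inf_c\,[u-c]_{q,B(z,\rho)}\leq R^{C_n}\rho\,[\nabla u]_{B(z,L\rho)}\ .$$
\end{lem}

\begin{proof}
We may take $u$ real. First consider a ball $B'=B(z',\rho)\subset B(z,L\rho/2)$ for which
\begin{equation}\label{good}
\int_{15B'}J^{-2}d\mu\leq R\rho^{2n}\ .
\end{equation}
Let $c$ be a median of $u$ on $V\cap B'$, and let $x\in V\cap2B'$ with $u(x)\neq c$. Truncate $(u(x)-u)/(u(x)-c)$ to the interval $[0,1]$. The resulting function $v$ vanishes at $x$ and equals $1$ on at least half of $V\cap B'$.

Take unitary affine coordinates centered at $x$, and parametrize the sheet of $Y$ through $x$ by its projection $\tau w\in T_xY$. For $|w|\leq12R$, the metric on $\OO(k)$ is $e^{-|w|^2+o(1)}$, since $k\rho^4/\ell^2\to0$. So Lemma \ref{kernel} applies with radius $4R$, with $\Lambda=2\log k$, and with $J_0\asymp J$. Its left side is bounded below by a positive constant. By \eqref{good}, the term containing $R^{-2n-1}$ is $O(\Lambda^pR^{-1/2})$, which tends to zero. Hence
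$$|u(x)-c|\leq C\Lambda^p\int_{V\cap15B'}|\nabla u|\,J^{-1}\,d(x,\cdot)^{1-2m}\,\omega^m\ .$$
By Lelong's monotonicity formula, $V\cap B(y,t)$ has volume at most $CR^{2p}t^{2m}$ for $y\in15B'$ and $t\leq20\rho$. Integrate in $x$, and then use Cauchy-Schwarz with \eqref{good}. This bounds $[u-c]_{1,2B'}$, and \eqref{MS2} gives
\begin{equation}\label{goodP}
[u-c]_{B'}\leq R^{C_n}\rho\,[\nabla u]_{15B'}\ .
\end{equation}

Now choose $r$ by Lemma \ref{KR} (2), with center $z$ and weight $J^{-2}$. The shell $T=B(z,L\rho)\cap\{r\leq d(z,\cdot)\leq r+\rho\}$ is connected. Cover it by $O(1)$ balls of radius $\rho/2$ with centers in $T$. Their doubles satisfy \eqref{good}. Chaining \eqref{goodP} through the overlaps gives a single constant $c$ with
$$\int_T|u-c|^2d\mu\leq R^{C_n}\rho^2\int_{B(z,L\rho)}|\nabla u|^2d\mu\ .$$
Apply the second inequality in \eqref{MS} to $\zeta(u-c)$, where $\zeta$ falls from $1$ to $0$ across $T$. This extends the bound from $T$ to $B(z,2\rho)$. Another application of \eqref{MS2} finishes the proof.
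\end{proof}

\begin{prop}\label{local}
Let $B=B(z,r)$ be regular, and let $u$ be locally Lipschitz on $V^\circ$.
\begin{enumerate}
\item If $u$ is a function, then $\inf_c[u-c]_{q,B}\prec r[\nabla u]_{2B}$.
\item Let $u$ be an endomorphism. Let $\beta$ be an $\End\F$-valued $(m,m)$-form supported in $B$, with $\beta_Y=0$ and $|\nabla^j\beta|\leq r^{-j}$ for $j\leq2$. Then
$$r^{-2n}\Bigl|\int\tr(u\beta_V)\,d\mu\Bigr|\prec\tau[\nabla u]_{2B}+\tau^2r^{-2}[u]_{2B}\ .$$
\item If $u$ is an endomorphism and $B_0\Subset Y^\circ$ is a fixed ball, then
$$\inf_c\,[u-c\Id]_{B_0}\prec\|\nabla u\|+\tau\|u\|\ .$$
\end{enumerate}
For (1), the condition on $F$ may be omitted from the definition of $\ell$.
\end{prop}

\begin{proof}
Let $R$ and $\rho$ be as in Lemma \ref{micro}, with $\epsilon$ arbitrarily small. Take a maximal $\rho/4$-separated set $\{z_i\}$ in $\frac74B$ and put $B_i=B(z_i,\rho)$. Choose a partition of unity $\chi_i$ subordinate to the $\frac12B_i$, with $|\nabla^j\chi_i|\leq C\rho^{-j}$.

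In the radial gauge at $z_i$, the connection matrix on $2LB_i$ is $O(\rho r^{-2})$ and its derivative is $O(r^{-2})$. Let $u_i$ be the section which in this gauge is the constant equal to the mean of $u$ over $V\cap B_i$. Put
$$U=\sum\chi_iu_i\ ,\qquad E_i=[\nabla u]_{2LB_i}+\rho r^{-2}[u]_{2LB_i}\ ,$$
omitting the last term if $u$ is a function. Apply Lemma \ref{micro} to the matrix entries, and compare $u_i$ with its neighbors on the overlaps. For those $B_i$ which meet $\frac32B$, we obtain
\begin{equation}\label{smooth}
[u-u_i]_{q,B_i}+\sup_{\frac34B_i}\bigl(|U-u_i|+\rho|\nabla U|+\rho^2|\nabla^2U|\bigr)\leq R^{C_n}\rho E_i\ .
\end{equation}
Since $|\nabla u_i|\leq CE_i$, it follows that for every scalar constant $c$,
\begin{equation}\label{transfer}
[u-c]_{q,B_i}\leq\inf_{\frac12B_i}|U-c|+R^{C_n}\rho E_i\ .
\end{equation}

For (1), bounded overlap gives $\sum E_i^2\leq C(r/\rho)^{2n}[\nabla u]_{2B}^2$. By \eqref{smooth} and the Sobolev-Poincar\'e inequality on $\frac32B\subset Y$, there is $c$ with
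$$r^{-2n}\int_{\frac32B}|U-c|^qd\nu\leq\bigl(R^{C_n}r[\nabla u]_{2B}\bigr)^q\ .$$
Sum the $q$-th powers of \eqref{transfer} with weight $(\rho/r)^{2n}$. The last term obeys the same bound, because $\sum E_i^q\leq(\sum E_i^2)^{q/2}$ and $nq-2n\leq q$.

For (2), write $u=(u-U)+U$. The first part contributes at most $R^{C_n}\rho^{2n+1}\sum E_i$. The scalar form $\tr(U\beta)$ has $\tr(U\beta)_Y=0$, and on $\frac34B_i$,
$$|dd^c\tr(U\beta)|\leq R^{C_n}\bigl(\rho^{-1}E_i+r^{-2}[u]_{B_i}\bigr)\ .$$
So Lemma \ref{equi} (3) bounds the second part. Cauchy-Schwarz in $i$ gives (2).

For (3), choose a connected smooth domain $B_0\Subset\Omega\Subset Y^\circ$ on which all parallel endomorphisms are scalar. It exists because the dimension of the space of parallel endomorphisms stabilizes along an exhaustion of $Y^\circ$. By Rellich's lemma,
$$\inf_c\|U-c\Id\|_{L^2(\Omega,\nu)}\leq C\|\nabla U\|_{L^2(\Omega,\nu)}\ .$$
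Construct $U$ on a neighborhood of $\overline\Omega$, with $r$ fixed, and use \eqref{smooth} and \eqref{transfer}.
\end{proof}

Part (1) is a Sobolev inequality with exponent $q>2$. The constant in Moser's iteration is polynomial in the Sobolev constant, so we have the following.

\begin{cor}\label{moser}
Fix $\theta>0$. Let $B$ be regular of radius $r$. If $\phi\geq0$ is Lipschitz and $\Delta_V\phi\geq-b$ weakly on $V\cap B$, for a constant $b\geq0$, then
$$\sup_{V\cap\frac12B}\phi\prec[\phi]_{\theta,B}+br^2\ .$$
\end{cor}

\subsection{Estimates across the singular set}

The next inequality needs no control of the geometry of $Y$ near $D$.

\begin{prop}[{\sc Hardy inequality}]\label{hardy}
Let $D$ be as in Lemma \ref{scale}. For functions $v\in\WW$ and $t\geq k^\delta\tau$,
$$\int_{\NN_t(D)}|v|^2d\mu\prec t^2\|v\|_W^2\ .$$
\end{prop}

\begin{proof}
We may assume that $v$ is real with compact support in $V^\circ$, and that $t$ is small and dyadic.

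\emph{Step 1: a barrier.} By compactness, there are finitely many linear projections $\pi_a$ to $\PP^n$, with centers disjoint from $Y$, such that on every $n$-plane in $T\PP^N|_Y$ some $d\pi_a$ is uniformly injective. Choose hypersurfaces $D_a\supset\pi_a(D)$. Mollify the current $[D_a]$ by convolution over $U(n+1)$ at scale $Ct$. The result is a semipositive form whose potential relative to $(\deg D_a)\omega$ is $O(|\log t|)$. By Lelong's lower bound for the area of $D_a$, its trace is at least $ct^{-2}$ on $\pi_a(Y\cap\NN_{2t}(D))$.

Add the pullbacks of these forms. We obtain $\vartheta=C\omega+dd^c\psi\geq0$ on $Y$, with $0\leq\psi\leq C\log k$, whose trace along $Y^\circ$ is at least $ct^{-2}$ on $\NN_{2t}(D)$. On $V$ we have $\Delta_V\psi^2\geq c|\nabla\psi|^2-C\log k$. Integration against $v^2$ gives $\|v\nabla\psi\|\leq C\log k\,\|v\|_W$. Put $\vartheta_V=(\vartheta\wedge\omega^{m-1})_V$. A second integration by parts gives
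\begin{equation}\label{CLN}
\int v^2\vartheta_V\,d\mu\leq C\log k\,\|v\|_W^2\ .
\end{equation}

\emph{Step 2: the set where the barrier degenerates.} Let $R=k^\epsilon$ and $\rho=R\tau$, with $\epsilon<\delta/2$. Put $\eta=R^{-2p-2}$ and
$$E=\{y\in V^\circ\cap\NN_{2t}(D):\ \vartheta_V(y)\leq\eta t^{-2}\}\ .$$
At a point of $Y^\circ\cap\NN_{2t}(D)$, the form $\vartheta$ has an eigenvalue at least $ct^{-2}$. So the proportion of $m$-planes on which its trace is $O(\eta t^{-2})$ is $O(\eta)$. Apply Lemma \ref{KR} (2) to $w=c\,1_E/\eta$, for each of the $O(\log k)$ values of $t$. Then every $x\in Y$ is surrounded by a shell $T=\{r\leq d(x,\cdot)\leq r+\rho\}$ with
$$\int_{E\cap T}\omega^m\leq Ck^p\eta R\rho^{2n}=CR^{-1}\rho^{2m}\ .$$
H\"older's inequality and the first inequality in \eqref{MS}, applied to a cut-off of $v^2$, give
$$\int_{E\cap T}v^2d\mu\leq CR^{-\frac1{2m}}\int_{\NN_{L\rho}(x)}(\rho^2|\nabla v|^2+v^2)\,d\mu\ .$$
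The second inequality in \eqref{MS} gives
$$\int_{\NN_\rho(x)}v^2d\mu\leq C\rho^2\int_{\NN_{L\rho}(x)}|\nabla v|^2d\mu+C\int_Tv^2d\mu\ .$$

\emph{Step 3: summation.} Sum over $x$ in a $\rho$-net of $Y\cap\NN_t(D)$. The balls $\NN_{L\rho}(x)$ lie in $\NN_{2t}(D)$ and have bounded overlap. On $T\setminus E$ we use \eqref{CLN}. With $I(t)=\int_{\NN_t(D)}v^2d\mu$, we get
$$I(t)\leq CR^{2p+2}\log k\ t^2\|v\|_W^2+CR^{-\frac1{2m}}I(2t)\ .$$
For large $k$ the last coefficient is less than $1/8$. Iterate until $t$ is of order one. Since $\epsilon$ is arbitrary, the result follows.
\end{proof}

\begin{cor}\label{poincare}
If $u\in\WW$ is an endomorphism with $\int\tr u\,d\mu=0$, then $\|u\|\prec\|\nabla u\|$.
\end{cor}

\begin{proof}
Let $v\in\WW$ be a function and put $t=k^{-\epsilon}$. By semialgebraic triviality \cite{Hardt}, $Y\setminus\NN_t(D)$ is a deformation retract of $Y\setminus D$ for small $t$, so it is connected. By Lemma \ref{scale}, it is covered by $O(t^{-2n})$ balls of radius $ct$ to whose doubles Proposition \ref{local} (1) applies. Chaining these inequalities gives a constant $c'$ with
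$$\|v-c'\|_{L^2(V\setminus\NN_t(D))}\prec t^{-3n}\|\nabla v\|\ .$$
By Proposition \ref{hardy}, the $L^2$ norm of $v-c'$ on $\NN_t(D)$ is at most $\frac12\|v-c'\|_W$. As $\epsilon$ is arbitrary, we conclude that $\|v\|\prec\|\nabla v\|+[v]_{B_0}$.

Apply this to $v=|u-c\Id|$, with $c$ from Proposition \ref{local} (3). Then $\|u\|\leq\|u-c\Id\|\prec\|\nabla u\|+\tau\|u\|$, and the last term is absorbed.
\end{proof}

For an $\End\F$-valued $(m,m)$-form $\beta$ on $Y^\circ$, define
$$\beta^\sharp(y)=\sup_{B(y,3\ell(y))}\sum_{j\leq2}\ell(y)^j|\nabla^j\beta|\ ,\qquad \|\beta\|_*=\|\beta^\sharp\|_{L^2(\nu)}+\Bigl(\int|\beta|^2d\mu\Bigr)^{1/2}.$$
By \eqref{Fbounds}, Lemma \ref{KR} (1) and Markov's inequality, $\|\kappa\|_*\prec1$.

\begin{prop}\label{key}
If $\beta_Y=0$ and $u\in\WW$ is an endomorphism, then
$$\Bigl|\int\tr(u\beta_V)\,d\mu\Bigr|\prec\|\beta\|_*\bigl(\tau\|u\|_W+\tau^2\sup|u|\bigr)\ .$$
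\end{prop}

\begin{proof}
Put $t_0=k^\delta\tau$. Lemma \ref{KR} (1) and Markov's inequality give $\mu(\Sigma_t)\prec t^4$ for dyadic $t\geq t_0$. By Lemma \ref{scale} and Proposition \ref{hardy},
\begin{equation}\label{tube}
\|u\|_{L^2(V\cap\{\ell<t\})}\prec t\|u\|_W+t^2\sup|u|\qquad(t\geq t_0)\ .
\end{equation}
Take a Whitney cover of $\{\ell\geq t_0\}$ by regular balls $B_i=B(z_i,\ell(z_i))$ whose doubles have bounded overlap. Choose $\chi_i\geq0$ supported in $B_i$, with $|\nabla^j\chi_i|\leq C\ell(z_i)^{-j}$ and $\sum\chi_i\leq1$, and with $\sum\chi_i=1$ on $\{\ell\geq t_0\}$.

Apply Proposition \ref{local} (2) to each $\chi_i\beta$ and sum by Cauchy-Schwarz. Estimate the rest of the integral directly. The left side of the proposition is then
$$\prec\|\beta\|_*\Bigl(\tau\|\nabla u\|+\tau^2\|\ell^{-2}u\|_{L^2(V\cap\{\ell\geq t_0/2\})}+\|u\|_{L^2(V\cap\{\ell<t_0\})}\Bigr)\ .$$
Split the middle term according to the dyadic size of $\ell$, and use \eqref{tube}. The bracket is $\prec t_0\|u\|_W+t_0^2\sup|u|$. Since $\delta$ is arbitrary, this proves the result.
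\end{proof}

\section{The restriction theorem and the energy estimate}

Corollary \ref{poincare} and Proposition \ref{key} have the following consequence.

\begin{cor}\label{coercive}
Suppose that $u\in\WW$ satisfies $|u|\leq C$, $\int\tr u\,d\mu=0$ and $\|\nabla u\|^2\leq C|\int\tr(uK)\,d\mu|$. Then $\|u\|_W\prec\tau$.
\end{cor}

\begin{proof}
We have $\|u\|_W^2\prec\|\nabla u\|^2\prec\tau\|u\|_W+\tau^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main} (I)}

First let $m=1$, so that $V\subset Y^\circ$ is a smooth curve and $\int\tr K\,d\mu=0$. Suppose $\pi$ is the orthogonal projection onto a nonzero proper subbundle whose slope is at least that of $\F|_V$. The Chern-Weil formula gives $c\|\nabla\pi\|^2\leq\int\tr(\pi K)\,d\mu$. By Corollary \ref{coercive}, the trace-free part of $\pi$ has norm $\prec\tau$. This is impossible, since its pointwise norm is bounded below.

For general $m$, cut $V$ by $m-1$ further random hypersurfaces. If $\F_V$ is not stable, then almost surely its restriction to the resulting curve is not stable. So the probability of this event also tends to zero. \qed

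\subsection{Proof of Theorem \ref{main} (II)}

Write $h_V=he^s$ and $u=\tanh s$. Scale $h_V$ so that $\int\tr u\,d\mu=0$. The form $a=A_V-A|_V=e^{-s}\partial e^s$ satisfies $\ii\db a\wedge\omega^{m-1}=-K\omega^m$. For $\End\F$-valued $1$-forms put
$$(\alpha,\alpha')=k^{-p}\int_V\ii\tr(\alpha\wedge\alpha')\wedge\omega^{m-1}\ .$$
Then for every Lipschitz endomorphism $g$ with compact support in $V^\circ$,
\begin{equation}\label{weak}
(\db g,a)=\int\tr(gK)\,d\mu\ .
\end{equation}

Let $\Phi$ be a smooth function with derivative $\chi$. Then $\partial\tr\Phi(s)=\tr(\chi(s)a)$. As in \cite{UY,Sim}, in a unitary basis which diagonalizes $s$ at a point, we get
\begin{equation}\label{identity}
\Delta_V\tr\Phi(s)=\tr(\chi(s)K)+\sum_{i,j}\frac{e^{s_j-s_i}-1}{s_j-s_i}\cdot\frac{\chi(s_i)-\chi(s_j)}{s_i-s_j}\,|(\partial s)_{ij}|^2\ .
\end{equation}
In this formula the norm of a $(1,0)$-form is defined by $|\alpha|^2\omega^m=\ii\alpha\wedge\bar\alpha\wedge\omega^{m-1}$. Since $|\tanh x-\tanh y|\leq C(1-e^{-|x-y|})$, the choice $\chi=\tanh$ gives
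\begin{equation}\label{tanh}
\Delta_V\tr\log\cosh s\geq c|\nabla u|^2+\tr(uK)\ .
\end{equation}
Next take $\chi(x)=x$ and keep the terms with $i=j$. This gives $\Delta_V(b+|s|^2)^{1/2}\geq-|K|$ for every $b>0$, and hence $\Delta_V|s|\geq-|K|$ weakly. For $\phi=(1+|s|^2)^{1/2}$ it follows that
\begin{equation}\label{phi}
\Delta_V(\phi-2\phi^{1/2})\geq c|\nabla\phi^{1/4}|^2-|K|\ .
\end{equation}

We claim that \eqref{tanh} and \eqref{phi} can be integrated over $V^\circ$. By Theorem \ref{DUY}, local sections of $\F$ and $\F^*$ are bounded along $V$ for both $h$ and $h_V$. The map $\F\otimes\F^*\to\End\F$ is surjective off $Z$. So locally there are holomorphic functions $f_i$, with common zeros in $Z$, such that each $f_i\Id$ lies in its image. Then $|f_i|^2e^{\pm s}$ is bounded. The {\L}ojasiewicz inequality gives $|s|=O(|\log d(\cdot,V\cap Z)|)$ near $V\cap Z$. By \eqref{cutoff}, $\int(1+|s|)|\Delta_V\zeta_t|\,d\mu\to0$ as $t\to0$, which proves the claim.

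Since $K\in L^1(\mu)$, we conclude that $u\in\WW$ and
\begin{equation}\label{energy}
c\|\nabla u\|^2\leq-\int\tr(uK)\,d\mu\ ,\qquad \|\nabla\phi^{1/4}\|^2\leq C\int|K|\,d\mu\prec1\ .
\end{equation}
Corollary \ref{coercive} now gives
\begin{equation}\label{II}
\|u\|_W\prec\tau\ ,
\end{equation}
which is (II). \qed

\begin{cor}\label{first}
On compact subsets of $Y^\circ$ we have $|s|\prec k^{-1/(n+2)}$ and $\|a\|_{L^2}\prec\tau$.
\end{cor}

\begin{proof}
On a compact set $K$ is bounded. Let $B$ be a fixed small ball. By \eqref{II}, $\phi\leq2$ on at least half of $V\cap B$. So \eqref{energy} and Proposition \ref{local} (1) give $[\phi^{1/4}]_B\prec1$. Corollary \ref{moser} with $\theta=1/2$ then gives $|s|\prec1$ on compact sets.

As $|s|\leq C(1+|s|)|u|$, the $L^2$ norm of $s$ on a compact set is $\prec\tau$. Corollary \ref{moser} on balls of radius $r$ gives $|s|\prec r^{-n}\tau+r^2$. Take $r=\tau^{1/(n+2)}$. Finally, $|a|\leq C|\nabla u|$ where $|s|\leq1$.
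\end{proof}

\section{The sharp rate}

\subsection{An estimate in a weak norm}

We first solve a linear equation on the singular variety.

\begin{lem}\label{green}
Let $b$ be a smooth endomorphism supported in a fixed compact subset of $Y^\circ$. There are a constant $c_b$ and a smooth endomorphism $g$ on $Y^\circ$, linear in $b$, such that $\Delta_Yg=b-c_b\Id$ and
$$\sup|g|+\|\nabla g\|_{L^2(\nu)}+\|\beta(g)^\sharp\|_{L^2(\nu)}\leq C\|b\|_{C^5}\ .$$
\end{lem}

\begin{proof}
Assume $\|b\|_{C^5}=1$. The Michael-Simon inequality on $Y$ and Kato's inequality embed $W^{1,2}_0(Y^\circ,\End\F)$ in $L^q$, and hence compactly in $L^2$. The kernel of $\nabla$ on this space is $\C\Id$. So there is a solution $g\perp\Id$ with bounded $W^{1,2}$ norm. It is bounded, by Moser's iteration for $|g|$.

Put $\alpha=\partial\db g$, so that $\alpha^*=\db\partial g^*$. The trace of $\alpha$ with respect to $\omega$ is bounded. With $\zeta=\zeta_t$ as in \eqref{cutoff}, the Hodge-Riemann relation gives
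$$\int\zeta^2|\alpha|^2d\nu\leq C+C\Bigl|\int_Y\zeta^2\tr(\partial\db g\wedge\alpha^*)\wedge\omega^{n-2}\Bigr|\ .$$
We have $\partial\alpha^*=[F,\partial g^*]$ and, by the Bianchi identity, $\db[F,\partial g^*]=[F,\alpha^*]$. Integrate by parts twice. The last integral is then at most
$$C\int\bigl(\zeta^2|F||\alpha|+\zeta|\nabla\zeta||\nabla g|(|\alpha|+|F|)\bigr)\,d\nu\ .$$
Since $g$ is bounded, Caccioppoli's inequality gives
$$\int|\nabla\zeta|^2|\nabla g|^2d\nu\leq Ct^{-4}\nu(\NN_{3t}(Z))\leq C\ .$$
Letting $t\to0$, we obtain $\|\alpha\|_{L^2(\nu)}\leq C$.

Interior estimates give $|\nabla^jg|\leq C\ell^{-j}$ for $j\leq5$. Moreover $d_A\alpha=[F,\db g]$, and the K\"ahler identities express $d_A^*\alpha$ in terms of $[F,\db g]$ and $\nabla b$. Elliptic estimates and \eqref{Fbounds} therefore give
$$\beta(g)^\sharp(y)^2\leq C\ell(y)^{-2n}\int_{B(y,20\ell(y))}(1+|F|^2+|\alpha|^2)\,d\nu\ .$$
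Integrate in $y$.
\end{proof}

\begin{prop}\label{dual}
There is an integer $l$ such that, for smooth endomorphisms $b$ supported in a fixed compact subset of $Y^\circ$,
$$\Bigl|\int\tr(ub)\,d\mu\Bigr|\prec\tau^2\|b\|_{C^l}\ .$$
\end{prop}

\begin{proof}
By Fourier expansion in finitely many charts, there are fixed endomorphisms $b_j$, supported in a fixed compact set and with $\|b_j\|_{C^5}\leq j^{-2}$, such that every $b$ as above equals $\sum c_jb_j$ with $|c_j|\leq C\|b\|_{C^l}$. Let $g_j$ be given by Lemma \ref{green}. Almost surely $g_j|_V\in\WW$ for all $j$. Put
$$\Xi_j=\|b_j\|_{C^5}+\|\beta(g_j)\|_*+\tau^{-2}\Bigl|\int\tr(g_jK)\,d\mu\Bigr|\ .$$
The form $\tr(g_j\kappa)$ is in $L^2$ and has zero fiber average. Since $n\geq2$, Lemma \ref{KR} (1) gives $\EE\,\Xi_j\leq(\log k)^Cj^{-2}$. Thus $\sum\Xi_j\prec1$.

It now suffices to prove $|\int\tr(ub)\,d\mu|\prec\tau^2$ for $b=b_j/\Xi_j$, uniformly in $j$. Put $g=g_j/\Xi_j$. Then
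\begin{equation}\label{gbounds}
\sup|g|+\sup|\Delta_Yg|+\|\beta(g)\|_*\leq C\ ,\qquad \Bigl|\int\tr(gK)\,d\mu\Bigr|\leq\tau^2\ .
\end{equation}
The integrations by parts below are justified by the cut-offs \eqref{cutoff}.

Let $v=|u|$. We first show that
\begin{equation}\label{weighted}
\|v\nabla g\|\prec\tau\ .
\end{equation}
Along $V$, the section $2\Delta_Vg-[K,g]$ is a negative multiple of $\nabla^*\nabla g$. Pair it with $v^2g$ and use $\Delta_Vg=\Delta_Yg+\beta(g)_V$. This gives
$$\|v\nabla g\|^2\leq C\|v\|_W^2+C\Bigl|\int\tr\bigl(v^2g^*\beta(g)_V\bigr)d\mu\Bigr|+C\Bigl|\int\tr\bigl(v^2[g,g^*]K\bigr)d\mu\Bigr|\ .$$
By Proposition \ref{key} and \eqref{II}, the right side is $\prec\tau^2+\tau\|v\nabla g\|$. This proves \eqref{weighted}.

Let $\psi$ be a smooth function of $|u|^2$ which equals $1$ near $u=0$ and vanishes for $|u|\geq1/2$. Then
$$|\psi-1|\leq Cv\ ,\qquad |\nabla\psi|\,|a|\leq C|\nabla u|^2\ ,\qquad |\psi a-\partial u|\leq Cv|\nabla u|\ .$$
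Use \eqref{weak} with the test section $\psi g$. We obtain
$$\int\tr(\psi gK)\,d\mu=(\db g,\partial u)+O\bigl(\|\nabla u\|^2+\|v\nabla g\|\,\|\nabla u\|\bigr)\ .$$
The error is $\prec\tau^2$. So is the left side, by \eqref{gbounds} and Proposition \ref{key} applied to $(\psi-1)g$, whose $W$-norm is $\prec\tau$. Finally, since $\int\tr u\,d\mu=0$,
$$(\db g,\partial u)=\int\tr(u\Delta_Vg)\,d\mu=\int\tr(ub)\,d\mu+\int\tr\bigl(u\beta(g)_V\bigr)\,d\mu\ .$$
The last integral is $\prec\tau^2$ by Proposition \ref{key}.
\end{proof}

\subsection{Proof of Theorem \ref{main} (III)}

The estimate for the connections is in Corollary \ref{first}. The estimate for $s$ follows from that corollary by applying the next lemma finitely many times, with $\delta$ small.

\begin{lem}
Let $S=k^{-\gamma}$ with $\gamma>0$, and let $0<\delta<1/4$. If $|s|\prec S$ on every compact subset of $Y^\circ$, then on every compact subset of $Y^\circ$,
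$$|s|\prec k^{4\delta}\tau^2+k^{-\delta}S+S^2\ .$$
\end{lem}

\begin{proof}
All balls below are centered in a compact set and have radius at most a small constant $r_0$. Put $t=k^\delta\tau$.

\emph{Step 1: the gradient.} By \eqref{identity}, $\Delta_V|s|^2\geq c|\nabla s|^2+2\tr(sK)$ where $|s|\leq1$. Let $B$ have radius $r\geq t$, and integrate against $\zeta^2$, where $\zeta$ is a cut-off between $B$ and $2B$. Apply Proposition \ref{local} (2) to $\zeta^2s$ and a cut-off of $\kappa$. We get
$$[\zeta\nabla s]_{2B}^2\prec S^2r^{-2}+\tau\bigl([\zeta\nabla s]_{2B}+S/r\bigr)\ ,$$
and therefore
\begin{equation}\label{cacc}
[\nabla s]_B\prec S/r+\tau\ .
\end{equation}

\emph{Step 2: averages at scale $t$.} Choose a unitary frame near $x$, with uniformly bounded derivatives. Let $b=t^{-2n}\chi e$, where $e$ is a constant matrix of norm one and $\chi$ is a standard cut-off between $B(x,t/2)$ and $B(x,t)$. Solve $\Delta_Yg_0=b$ on $B(x,r_0)$ with zero boundary values. Let $g$ be the product of $g_0$ with a cut-off between $B(x,r_0/4)$ and $B(x,r_0/2)$. Kato's inequality, the maximum principle and interior estimates give
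$$|\nabla^jg|\leq C_j\bigl(t+d(x,\cdot)\bigr)^{2-2n-j}\ ,\qquad \Delta_Yg=b+b'\ ,\qquad \|b'\|_{C^l}\leq C\ .$$
Since $a=\partial s+O(|s||\nabla s|)$, equation \eqref{weak} becomes
\begin{align*}
\int\tr(sb)\,d\mu={}&\int\tr(gK)\,d\mu-\int\tr(sb')\,d\mu-\int\tr\bigl(s\beta(g)_V\bigr)\,d\mu\\
&+O\Bigl(\int|\nabla g||s||\nabla s|\,d\mu\Bigr)\ .
\end{align*}
The first term is $\prec\tau^2$ by Lemma \ref{equi} (3), because $\int(t+d(x,\cdot))^{-2n}d\nu=O(\log k)$. The second is $\prec\tau^2+S^3$ by Proposition \ref{dual}, because $|s-u|\leq C|s|^3$.

For the other two terms, use a dyadic partition of unity around $x$, with $O(\log k)$ scales $r\in[t,r_0]$. By Proposition \ref{local} (2) and \eqref{cacc}, the scale $r$ contributes $\prec\tau(S/r+\tau)$ to the third term. It contributes $\prec rS(S/r+\tau)$ to the fourth. Altogether,
$$\Bigl|\int\tr(sb)\,d\mu\Bigr|\prec T:=\tau^2+k^{-\delta}S+S^2\ .$$

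\emph{Step 3: the supremum.} By Step 2, the $\chi$-weighted mean of $s$ is $\prec T$. Proposition \ref{local} (1), applied to the entries of $s$, gives
$$[s]_{B(x,t)}\prec T+t\bigl([\nabla s]_{B(x,2t)}+S\bigr)\ .$$
Let $B$ have radius $r=k^{2\delta}\tau$. Cover it by balls $B(x,t)$ with bounded overlap, and use \eqref{cacc} on $2B$. Then
$$[s]_B\prec T+t(S/r+\tau)\prec T+k^\delta\tau^2\ .$$
Corollary \ref{moser} gives $\sup_{V\cap\frac12B}|s|\prec[s]_B+r^2$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{optimal}}

A Hermitian form on $\C^n$ whose trace on every $m$-plane vanishes is zero, since $1\leq m<n$. So the fiber average of the function defining $|K|^2$ is positive wherever $\ii F\neq\lambda\omega\Id$. By Lemma \ref{KR} (1), there is a cut-off $\zeta$ supported in the interior of $Q$ such that $\int\zeta|K|^2d\mu\geq c$ with probability tending to one.

On $Q$, the endomorphism $K$ is a smooth function of the point and the tangent plane. Hence $|\nabla K|\leq C(1+|d\gamma_V|)$, where $\gamma_V$ is the Gauss map of $V\subset\PP^N$. The Pl\"ucker coordinates of $\gamma_V$ are Jacobian minors of the $\sigma_j$ and of fixed equations of $Y$. They have degree $O(k)$. By the formulas of Crofton and B\'ezout, $\int|d\gamma_V|^2d\mu\leq Ck$. Thus $\|\nabla(\zeta K)\|\leq Ck^{1/2}$. Now \eqref{weak} with $g=\zeta K$ gives
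$$\|a\|_{L^2(V\cap\operatorname{supp}\zeta)}\geq ck^{-1/2}\ .$$

Choose any scaling of $h_V$ and put $S=\sup_{V\cap Q}|s|$. We may assume $S\leq1$. Then $\Delta_V|s|^2\geq c|a|^2-CS$ on $V\cap Q$, by \eqref{identity}. Integrate against a cut-off supported in $Q$ and equal to one on $\operatorname{supp}\zeta$. This gives $ck^{-1}\leq CS$. \qed

\begin{exam}\label{example}
Let $Y=\PP^1\times\PP^1\subset\PP^3$ and $\F=\OO(1,-1)$, so that $\lambda=0$ and $\Delta_Vs=K$. Let $C_0$ be a union of $k$ distinct lines from each ruling, and let $C_t$ be a smoothing of $C_0$. There are bounded functions $v_t$ on $C_t$, equal to $1$ along one family of lines and to $-1$ along the other, outside shrinking neighborhoods of the nodes. Since the moduli of the necks tend to infinity, we can arrange $\|\nabla v_t\|\to0$ as $t\to0$. But $|\int v_tK\,d\mu|\to4\pi$. Hence $\|\nabla s\|\to\infty$. As $\|\nabla s\|^2\leq C\int|s|\,d\mu$ for every scaling, $\int|s|\,d\mu\to\infty$ as well.

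Now choose the lines equidistributed, and take $t=t(k)$ sufficiently small. This gives smooth curves $V_k$ with $k^{-1}[V_k]\to\omega$ along which neither the metrics nor the connections converge.
\end{exam}

\begin{thebibliography}{99}

\bibitem{AG1} M. Ancona and D. Gayet, \emph{Metric and spectral aspects of random complex divisors}, arXiv:2311.09679.

\bibitem{AG2} M. Ancona and D. Gayet, \emph{Lower bound for the Cheeger constant of random complex curves}, arXiv:2503.01489.

\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987), 803--847.

\bibitem{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, Geometry and analysis on complex manifolds, World Scientific, 1994, 39--50.

\bibitem{BSZ} P. Bleher, B. Shiffman and S. Zelditch, \emph{Universality and scaling of correlations between zeros on complex manifolds}, Invent. Math. \textbf{142} (2000), 351--395.

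\bibitem{BG} L. Boccardo and T. Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. \textbf{87} (1989), 149--169.

\bibitem{CGNPPW} J. Cao, P. Graf, P. Naumann, M. P\u aun, T. Peternell and X. Wu, \emph{Hermite-Einstein metrics in singular settings}, arXiv:2303.08773.

\bibitem{Chen} X. Chen, \emph{Admissible Hermitian-Yang-Mills connections over normal varieties}, Math. Ann. (2025); arXiv:2205.12305.

\bibitem{CW} X. Chen and R. A. Wentworth, \emph{A Donaldson-Uhlenbeck-Yau theorem for normal varieties and semistable bundles on degenerating families}, Math. Ann. \textbf{388} (2024), 1903--1935.

\bibitem{Don85} S. K. Donaldson, \emph{Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. \textbf{50} (1985), 1--26.

\bibitem{Don87} S. K. Donaldson, \emph{Infinite determinants, stable bundles and curvature}, Duke Math. J. \textbf{54} (1987), 231--247.

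\bibitem{Fle} H. Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. \textbf{59} (1984), 635--650.

\bibitem{Hardt} R. Hardt, \emph{Semi-algebraic local-triviality in semi-algebraic mappings}, Amer. J. Math. \textbf{102} (1980), 291--302.

\bibitem{Hat} T. Hatziafratis, \emph{Integral representation formulas on analytic varieties}, Pacific J. Math. \textbf{123} (1986), 71--91.

\bibitem{Jin} S. Jinnouchi, \emph{The Kobayashi-Hitchin correspondence for nef and big classes}, arXiv:2603.10312.

\bibitem{MR} V. B. Mehta and A. Ramanathan, \emph{Restriction of stable sheaves and representations of the fundamental group}, Invent. Math. \textbf{77} (1984), 163--172.

\bibitem{MiSi} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

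\bibitem{Nak} H. Nakajima, \emph{Compactness of the moduli space of Yang-Mills connections in higher dimensions}, J. Math. Soc. Japan \textbf{40} (1988), 383--392.

\bibitem{NS} M. S. Narasimhan and C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. \textbf{82} (1965), 540--567.

\bibitem{Pan} C.-M. Pan, \emph{Gauduchon metrics and Hermite-Einstein metrics on non-K\"ahler varieties}, preprint, 2025.

\bibitem{SZ} B. Shiffman and S. Zelditch, \emph{Distribution of zeros of random and quantum chaotic sections of positive line bundles}, Comm. Math. Phys. \textbf{200} (1999), 661--683.

\bibitem{Sim} C. T. Simpson, \emph{Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988), 867--918.

\bibitem{Stout} E. L. Stout, \emph{An integral formula for holomorphic functions on strictly pseudoconvex hypersurfaces}, Duke Math. J. \textbf{42} (1975), 347--356.

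\bibitem{UY} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

\bibitem{ZZZ} C. Zhang, S. Zhang and X. Zhang, \emph{Non-abelian Hodge correspondence over singular K\"ahler spaces}, arXiv:2601.13071.

\end{thebibliography}

\end{document}
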